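\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{definition}
\newtheorem{situation}[theorem]{Situation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fpbar}{\overline{\FF}_p}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shN}{\mathcal{N}}
\newcommand{\shS}{\mathcal{S}}
\newcommand{\foa}{\mathfrak{a}}
\newcommand{\fom}{\mathfrak{m}}
\newcommand{\fon}{\mathfrak{n}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Syz}{Syz}
\DeclareMathOperator{\Proj}{Proj}
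\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\col}{col}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Hilbert-Kunz multiplicity in dimension two]
{Rationality and transcendence of the Hilbert-Kunz multiplicity in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the rationality problem for the Hilbert-Kunz multiplicity in dimension two. The multiplicity is rational for every primary ideal, homogeneous or not, in a two-dimensional graded ring over a field of characteristic $p$. It is also rational for every primary ideal in a two-dimensional local ring whose residue field is algebraic over $\FF_p$. Over every other field of characteristic $p$ there is a two-dimensional hypersurface with transcendental Hilbert-Kunz multiplicity. If the field is algebraically closed, one can take a normal surface singularity $z^D=h(x,y)$.
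\end{abstract}

\maketitle

\section*{Introduction}

Let $(R,\fom)$ be a Noetherian local ring of dimension $d$ and prime characteristic $p$, and let $I=(f_1,\dots,f_n)$ be an $\fom$-primary ideal. For $q=p^e$ put $I^{[q]}=(f_1^q,\dots,f_n^q)$. The lengths $\lambda(R/I^{[q]})$, whose study goes back to Kunz \cite{kunz}, form the Hilbert-Kunz function of $I$. Monsky \cite{monsky} proved that the limit
$$e_{HK}(I)=\lim_{q\to\infty}\lambda(R/I^{[q]})/q^d$$
exists, and he raised the question whether it is rational. It is called the Hilbert-Kunz multiplicity of $I$, and one writes $e_{HK}(R)$ for $e_{HK}(\fom)$.

The state of this question is as follows. In dimension one the multiplicity is an integer \cite{monsky}. In dimension two, Brenner \cite{brenner} proved that it is rational if the ring is graded and the ideal is homogeneous, and Trivedi \cite{trivedi} independently treated the graded maximal ideal. These proofs use Langer's strong Harder-Narasimhan filtration \cite{langer} of a syzygy bundle on the curve $\Proj R$. For homogeneous ideals in normal standard-graded rings of dimension two over $\Fpbar$, the Hilbert-Kunz function differs from $e_{HK}(I)q^2$ by an eventually periodic function \cite{brennerfunction}. Without a grading, the theory of $p$-fractals of Monsky and Teixeira \cite{mt1,mt2} gives rationality for the surfaces $z^D=h(x,y)$ over a finite field.

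In higher dimensions the answer is negative. Irrational multiplicities were first constructed by Brenner \cite{brennerirrational}. Das, Landsittel and Pham \cite{dlp} found ideals with transcendental multiplicity over uncountable algebraically closed fields of odd characteristic. Truong \cite{truong}, proving a conjecture of Monsky, obtained hypersurfaces over $\FF_2$ with irrational multiplicity in dimension four and transcendental multiplicity in dimension seven. All these examples have dimension at least three. As far as we know, the question has remained open for two-dimensional local rings, and even for inhomogeneous ideals in two-dimensional graded rings.

In this paper we answer it in both cases. First, the homogeneity of the ideal can be dropped from Brenner's theorem (Theorem \ref{graded}).

\begin{theoremintro}\label{intrograded}
Let $R$ be a two-dimensional $\NN$-graded ring, of finite type over a field $R_0$ of characteristic $p$. Then $e_{HK}(I)$ is rational for every $R_+$-primary ideal $I$.
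\end{theoremintro}

Whether the grading of the ring can be dropped as well depends on the residue field (Theorem \ref{algebraic} and Corollary \ref{anyfield}).

\begin{theoremintro}\label{introfield}
For a field $k$ of characteristic $p$ the following are equivalent.
\begin{enumerate}
\item The field $k$ is algebraic over $\FF_p$.
\item For every two-dimensional Noetherian local ring $(R,\fom)$ of characteristic $p$ with residue field $k$ and every $\fom$-primary ideal $I$, the number $e_{HK}(I)$ is rational.
\item For every two-dimensional domain $R=k[[x,y,z]]/(H)$, the number $e_{HK}(R)$ is algebraic.
\end{enumerate}
\end{theoremintro}

The negative part comes from our main result (Theorem \ref{main}). It shows that transcendence occurs in every characteristic and in the smallest possible dimension, for the maximal ideal of an isolated hypersurface singularity. It also shows that the result of Monsky and Teixeira does not extend to arbitrary fields.

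\begin{theoremintro}\label{intromain}
Let $K\neq\Fpbar$ be an algebraically closed field of characteristic $p$. There exist $h\in K[x,y]$ and $D\in\NN$ such that $R=K[[x,y,z]]/(z^D-h)$ is a normal domain and
$$e_{HK}(R)=c_0+c_1\sum_{i=0}^\infty b^{-p^i},$$
where $c_0,c_1\in\QQ$, $c_1>0$, and $b>1$ is a power of $p$. In particular, $e_{HK}(R)$ is transcendental.
\end{theoremintro}

The rationality statements rest on two observations. The module $\Syz(f_1,\dots,f_n)$ determines $e_{HK}(I)$ up to an integer, and a reflexive module $M$ is controlled by its quotient $M/(a,b)M$, for parameters $a,b$ which depend only on $R$. Over a finite field it follows that the modules $\Syz(f_1^q,\dots,f_n^q)$ repeat. Over a graded ring it follows that they can be graded for large $q$.

For Theorem \ref{intromain} we iterate the operation $J\mapsto (J^{[q]}:f)$ on ideals $J=(g_1,g_2)$ in two variables. This is the operation behind the $p$-fractals of \cite{mt1}, and Monsky used it in \cite{monskyquartic} to express certain Hilbert-Kunz functions through dynamical systems. We record the value of $g_2/g_1$ along finitely many smooth branches through the origin. A suitable periodic sequence of polynomials $f$ moves two of these values by prescribed M\"obius transformations, and the colength detects whether the two coincide. We arrange that in round $\nu$ they are $\theta^\nu$ and $1-(1-\theta)^\nu$, with $\theta$ transcendental over $\FF_p$. These agree exactly when $\nu$ is a power of $p$. This is Lech's example \cite{lech} of a linear recurrence with a non-periodic set of zeros.

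\section{Preliminaries}

All rings have characteristic $p$. We use the following standard reductions. If $(R,\fom)\to(S,\fon)$ is flat and $\fom S=\fon$, then $I$ and $IS$ have the same Hilbert-Kunz function. The multiplicity $e_{HK}(I)$ is an integral linear combination of the multiplicities of $I$ modulo the minimal primes of maximal dimension. For a finite extension $R\subseteq S$ of local domains we have, by \cite[Theorem 2.7]{wy},
\begin{equation}\label{finite}
e_{HK}(I)\,\rk_R(S)=e_{HK}(IS)\,[S/\fon:R/\fom].
\end{equation}

We write $\Syz(f_1,\dots,f_n)$ for the kernel of $(f_1,\dots,f_n):R^n\to R$. Let $R$ be a normal local domain of dimension two. If the $f_i$ generate a primary ideal, this module is reflexive of rank $n-1$. Reflexive $R$-modules $M$ are maximal Cohen-Macaulay, so for parameters $a,b$ we have
\begin{equation}\label{lengthM}
\lambda(M/(a,b)M)=\rk(M)\,\lambda(R/(a,b)).
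\end{equation}

The proof of the first lemma uses the local Euler characteristic from the work of Wahl \cite{wahl} and Langer \cite{langerchern} on Chern classes of surface singularities.

\begin{lemma}\label{samesyz}
Let $R$ be a complete normal local domain of dimension two. Let $I=(f_1,\dots,f_n)$ and $I'=(f'_1,\dots,f'_n)$ be $\fom$-primary ideals with $\Syz(f_1,\dots,f_n)\cong\Syz(f'_1,\dots,f'_n)$. Then for all $q=p^e$
$$\lambda(R/I^{[q]})-\lambda(R/I'^{[q]})=q^2\big(\lambda(R/I)-\lambda(R/I')\big).$$
\end{lemma}

\begin{proof}
By \cite{lipman} there is a resolution $X\to\Spec R$, an isomorphism over the punctured spectrum $U$, such that $I\shO_X=\shO(-Z)$ and $I'\shO_X=\shO(-Z')$ are invertible. For $\shE$ locally free on $X$ put
$$\epsilon(\shE)=\lambda\big(H^0(U,\shE)/H^0(X,\shE)\big)+\lambda\big(H^1(X,\shE)\big).$$
If $\shE'\subseteq\shE$ are locally free and agree on $U$, the cohomology sequence gives $\epsilon(\shE')-\epsilon(\shE)=\chi(\shE/\shE')$, where $\chi=\lambda(H^0)-\lambda(H^1)$.

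Let $\shS$ be the kernel of the surjection $\shO^n\to\shO(-Z)$ given by the $f_i$, and define $\shS'$ in the same way. The Frobenius $F$ of $X$ is flat, and
$$0\lra F^{e*}\shS\lra\shO^n\lra\shO(-qZ)\lra0$$
is exact. The sheaf on the left has the same sections over $X$ and over $U$, and the image of $H^0(X,\shO^n)$ is $I^{[q]}$. Taking cohomology we get
\begin{align*}
\lambda(R/I^{[q]})&=\epsilon(\shO(-qZ))+\epsilon(F^{e*}\shS)-n\epsilon(\shO)\\
&=\chi(F^{e*}\shO_Z)+\epsilon(F^{e*}\shS)-(n-1)\epsilon(\shO).
\end{align*}
Identify $\shS|_U$ with $\shS'|_U$. For large $l$ the sheaf $\shE=\shS(-lZ)$ lies in both $\shS$ and $\shS'$. Hence the left side of the asserted formula equals $\chi(F^{e*}\xi)$, where
$$\xi=[\shO_Z]-[\shS/\shE]-[\shO_{Z'}]+[\shS'/\shE]$$
in the Grothendieck group of coherent sheaves supported on the closed fiber.

Let $C$ and $C'$ be the one-dimensional cycles of $\shS/\shE$ and $\shS'/\shE$. The isomorphisms $\det\shS\cong\shO(Z)$ and $\det\shS'\cong\shO(Z')$ carry $\det\shE$ onto $\shO(Z-C)$ and $\shO(Z'-C')$. Over $U$ they differ by a unit of $H^0(U,\shO)=R$, so $Z-C=Z'-C'$. Thus $\xi$ is an integral combination of classes of closed points. On these $F^{e*}$ is multiplication by $q^2$, so $\chi(F^{e*}\xi)=q^2\chi(\xi)$.
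\end{proof}

The second lemma is known in the representation theory of Cohen-Macaulay modules, see \cite[\S 2]{takahashi}. We include the short argument. The same ideal $\foa$ is used in \cite{langerchern} to bound the reflexive hulls of Frobenius pull-backs.

\begin{lemma}\label{summand}
Let $R$ be a complete normal local domain of dimension two with perfect residue field. There is an $\fom$-primary ideal $\foa$ such that, for all parameters $a,b\in\foa$, every reflexive module $M$ is a direct summand of a second syzygy module of $M/(a,b)M$.
\end{lemma}

\begin{proof}
Since $R$ is a complete Cohen-Macaulay isolated singularity over a perfect field, there is an $\fom$-primary ideal $\foa$ which annihilates $\operatorname{Ext}^1_R(M,M')$ for all maximal Cohen-Macaulay $M$ and all finitely generated $M'$; see \cite[Chapter 6]{yoshino} or \cite[Chapter 15]{lw}.

Choose a surjection $\pi:G_0\to M$ with $G_0$ free and put $N=\pi^{-1}(aM)$. This is the pull-back of the extension $0\to\ker\pi\to G_0\to M\to0$ along multiplication by $a$. Hence $N\cong M\oplus\ker\pi$, and $N$ is reflexive. Choose a surjection $\pi':G_1\to N$ with $G_1$ free. The map
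$$G_1\oplus G_0\lra G_0,\qquad (u,w)\longmapsto\pi'(u)-bw,$$
has cokernel $M/(a,b)M$. As $b$ is a nonzerodivisor on $G_0/N=M/aM$, its kernel is $\{(u,w)\in G_1\oplus N:\pi'(u)=bw\}$. This is the pull-back of $\pi'$ along multiplication by $b$, so it is isomorphic to $N\oplus\ker\pi'$.
\end{proof}

Recall that second syzygy modules are unique up to free summands, and that the Krull-Schmidt theorem holds over complete local rings.

\section{The cases of an algebraic residue field and of a graded ring}

In this section we prove the two rationality theorems. The first uses a pigeonhole argument over a finite field, as do \cite{brennerfunction} and \cite{mt1}.

\begin{theorem}\label{algebraic}
Let $(R,\fom)$ be a two-dimensional Noetherian local ring whose residue field is algebraic over $\FF_p$, and let $I$ be $\fom$-primary. Then $e_{HK}(I)$ is rational. If $R$ is excellent and normal, then $\lambda(R/I^{[p^e]})-e_{HK}(I)p^{2e}$ is an eventually periodic function of $e$.
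\end{theorem}

\begin{proof}
We complete $R$ and extend its coefficient field to $\Fpbar$. This preserves the Hilbert-Kunz function, and it preserves normality if $R$ is excellent. By the reductions of Section 1 it remains to prove both claims for a complete normal domain over $\Fpbar$.

Such a ring is an isolated singularity, hence by \cite[Theorem 3.8]{artin} the completion of a variety over $\Fpbar$ at a closed point. The variety, the point and the ideal $I$ descend to a finite field. The complete local ring of the descended variety maps flatly to $R$, and its maximal ideal generates $\fom$. So it is normal and gives the same Hilbert-Kunz function. We may therefore assume that $R$ is complete and normal with finite residue field.

Write $I=(f_1,\dots,f_n)$ and $M_q=\Syz(f_1^q,\dots,f_n^q)$, and fix $a,b$ as in Lemma \ref{summand}. By \eqref{lengthM}, the $M_q/(a,b)M_q$ are modules of one fixed length over the finite ring $R/(a,b)$. So they fall into finitely many isomorphism classes. By Lemma \ref{summand} and Krull-Schmidt the same holds for the $M_q$, which all have rank $n-1$. Choose $q_1<q_2$ with $M_{q_1}\cong M_{q_2}$, and put $\varphi(q)=\lambda(R/I^{[q]})$. Lemma \ref{samesyz} gives
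$$\varphi(qq_2)-\varphi(qq_1)=q^2\big(\varphi(q_2)-\varphi(q_1)\big)$$
for all $q$. Dividing by $q^2$ and passing to the limit, we find
$$e_{HK}(I)=\frac{\varphi(q_2)-\varphi(q_1)}{q_2^2-q_1^2}.$$
The two formulas show that $q\mapsto\varphi(q)-e_{HK}(I)q^2$ takes the same value at $qq_1$ and at $qq_2$.
\end{proof}

For the second theorem we need Brenner's result \cite[Theorem 3.6, Corollary 3.7]{brenner}: a homogeneous $R_+$-primary ideal in a two-dimensional $\NN$-graded domain of finite type over an algebraically closed field has rational Hilbert-Kunz multiplicity.

\begin{theorem}\label{graded}
Let $R$ be a two-dimensional $\NN$-graded ring, of finite type over a field $K=R_0$. Then $e_{HK}(I)$ is rational for every $R_+$-primary ideal $I$.
\end{theorem}

\begin{proof}
We may assume that $K$ is algebraically closed and that $R$ is a domain. Adjoining roots of the algebra generators and normalizing, as in the proof of \cite[Corollary 3.7]{brenner}, we may assume by \eqref{finite} that $R$ is normal and that $R_1$ generates an $R_+$-primary ideal. Then $Y=\Proj R$ is a smooth curve and $\shO_Y(1)$ is invertible and ample. Let $\hat R$ be the completion at $R_+$. Choose homogeneous parameters $a,b\in R$ lying in the ideal $\foa\subseteq\hat R$ of Lemma \ref{summand}. Let $w$ bound the degrees of a set of homogeneous algebra generators of $R$.

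Write $I=(f_1,\dots,f_n)$, put $l=(n-1)\lambda(R/(a,b))$, and fix $q=p^e>lw$. All homogeneous components of $f_i^q$ have degree divisible by $q$. Hence $M=\Syz(f_1^q,\dots,f_n^q)$ and $T=M/(a,b)M$ are $\ZZ/q$-graded $R$-modules. Since $\dim_KT=l$ by \eqref{lengthM}, there are $w$ consecutive residue classes in which $T$ vanishes. Represent $\ZZ/q$ by an interval of $q$ integers which ends with these $w$ classes. Multiplication by an algebra generator never takes an occupied degree out of this interval. So $T$ becomes a $\ZZ$-graded $R$-module.

Consequently $T$ has a graded second syzygy module. The completion of an indecomposable finitely generated graded module is indecomposable \cite{ar}. By Lemma \ref{summand} and Krull-Schmidt we conclude that $\hat M\cong\hat N$ for a $\ZZ$-graded reflexive $R$-module $N$ of rank $n-1$.

Let $\shN$ be the corresponding bundle on $Y$, so that $N=\bigoplus_jH^0(Y,\shN(j))$. The double dual of $\bigwedge^{n-1}N$ is graded and has a free completion. Hence it is free, and $\det\shN\cong\shO_Y(c)$ for some $c$. For $d\gg0$ the bundle $\shN^\vee(d)$ is globally generated. Since it has rank $n-1$ and $Y$ is a curve, $n$ general sections generate it. Dualizing and comparing determinants gives an exact sequence
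$$0\lra\shN(-d)\lra\shO_Y^n\lra\shO_Y((n-1)d-c)\lra0.$$
Thus $N(-d)\cong\Syz(f_1',\dots,f_n')$ for forms $f_i'$ which generate an $R_+$-primary ideal $I'$. By Lemma \ref{samesyz}, applied over $\hat R$ to $I^{[q]}$ and $I'$, the number $q^2e_{HK}(I)-e_{HK}(I')$ is an integer. By Brenner's theorem $e_{HK}(I')$ is rational.
\end{proof}

\section{Colon ideals of Frobenius powers in the plane}

We turn to the construction of the examples, which does not use Section 2. In this section we compute one operation $J\mapsto(J^{[q]}:f)$, and we show that arbitrary initial data can be reached from the maximal ideal. We allow $p$-power roots of $x$ in the coefficients, because this will let us make the final equation reduced.

\begin{situation}\label{plane}
Let $K$ be an algebraically closed field and $P$ a power of $p$. Put $V=K[[x^{1/P}]]$ and $A=V[[y]]$, and let $v$ be the valuation of $V$ with $v(x)=1$. For an ideal $J\subseteq A$ put $\col(J)=\dim_K(A/J)/P$. For ideals extended from $K[[x,y]]$ this is the usual colength.

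Let $\Omega\subset xK[x]$ be a finite set, and let $E\geq1$ be an integer with $E>v(\omega-\omega')$ for all $\omega\ne\omega'$ in $\Omega$. For $\omega\in\Omega$ we make $A_\omega=V[[Y]]$ an $A$-algebra by $y\mapsto\omega+x^EY$.
\end{situation}

A polynomial $f\in V[y]$ \emph{lies at $\omega$} if
$$f=(y-\omega)^d+\sum_{i=1}^da_i(y-\omega)^{d-i}\qquad\text{with }v(a_i)>Ei.$$
Its image in $A_\omega$ is then $x^{Ed}$ times a distinguished polynomial in $Y$. For $\eta\ne\omega$ its image in $A_\eta$ belongs to $(\eta-\omega)^d(1+xA_\eta)$.

A \emph{divisor} is a nonzero formal sum $B=\sum b_\omega[\omega]$ with $b_\omega\in\NN$. Its support is written $|B|$, and its degree is $\sum b_\omega$. A polynomial \emph{of type $B$} is a product over $\omega\in|B|$ of polynomials of degree $b_\omega$ lying at $\omega$. For $\eta\notin|B|$ put
$$B(\eta)=\prod_{\omega\in|B|}(\eta-\omega)^{b_\omega}\in K[x].$$
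A polynomial of type $B$ then maps into $B(\eta)(1+xA_\eta)$.

A pair $g=(g_1,g_2)\in A^2$ is \emph{admissible} if it generates an ideal of finite colength and if for every $\omega\in\Omega$ its image in $A_\omega^2$ satisfies
$$g\in x^{m_\omega}\varepsilon\cdot\big((\sigma_1,\sigma_2)+xA_\omega^2\big)$$
for some $m_\omega\in\NN$, some unit $\varepsilon\in A_\omega$ and some $(\sigma_1,\sigma_2)\in K^2\setminus\{0\}$. We call $m_\omega$ the \emph{order} and $s_\omega=\sigma_2/\sigma_1\in\PP^1(K)$ the \emph{direction} of $g$ at $\omega$.

Finally, for $\beta,\gamma,\mu\in\PP^1(K)$ with $\beta\neq\gamma$ we define a self-map $\Phi_{\beta,\gamma,\mu}$ of $\PP^1(K)$. It fixes $\beta$ and $\gamma$, and in a coordinate with $\beta=0$ and $\gamma=\infty$ it sends $s\in K^\times$ to $\mu s$. For $\mu\in K^\times$ this is a M\"obius transformation. For $\mu=0$ it sends every point except $\gamma$ to $\beta$, and for $\mu=\infty$ it sends every point except $\beta$ to $\gamma$.

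\begin{lemma}\label{step}
In Situation \ref{plane}, let $f_B,f_C$ be polynomials of types $B=\sum b_\omega[\omega]$ and $C=\sum c_\omega[\omega]$, and let $q>2E\max(\deg B,\deg C)$ be a power of $p$. Let $J$ be generated by an admissible pair with orders $m_\omega$ and directions $s_\omega$. Suppose that $s_\omega=\beta$ on $|B|$ and $s_\omega=\gamma$ on $|C|$, where $\beta\ne\gamma$. Then $J'=(J^{[q]}:f_Bf_C)$ is generated by an admissible pair with orders $m'_\omega$ and directions $s'_\omega$, and the following hold.
\begin{enumerate}
\item For $\omega\in|B|\cup|C|$ we have $s'_\omega=s_\omega^q$. For all other $\omega$ we have $s'_\omega=\Phi_{\beta^q,\gamma^q,\mu_\omega}(s_\omega^q)$, where $\mu_\omega\in\PP^1(K)$ is the value of $C(\omega)/B(\omega)$ at $x=0$.
\item We have $m'_\omega=qm_\omega-\delta_\omega$, where
$$\delta_\omega=\begin{cases}v(C(\omega))&\text{if }s_\omega=\beta,\\ v(B(\omega))&\text{if }s_\omega=\gamma,\\ \max\{v(B(\omega)),v(C(\omega))\}&\text{otherwise.}\end{cases}$$
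\item We have
$$\col(J')=q^2\col(J)-q\sum_{\omega}(b_\omega+c_\omega)m_\omega+\sum_{\omega\in|B|}b_\omega v(C(\omega)).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $a=E\max(\deg B,\deg C)$. Let $(g_1,g_2)$ be the given pair. Apply to $(g_1^q,g_2^q)$ a constant invertible matrix which moves $\beta^q$ to $0$ and $\gamma^q$ to $\infty$, and call the result $G=(G_1,G_2)$. We work in this coordinate and apply the inverse matrix at the end. At each $\omega$ we have
$$G\in x^{qm_\omega}\varepsilon\cdot(\sigma+x^qA_\omega^2),$$
where $\varepsilon$ is a unit and $\sigma\in K^2$ represents $s_\omega^q$. In particular $G_2/G_1\in x^qA_\omega$ for $\omega\in|B|$.

Write $f_B=\prod f_\omega$ with $f_\omega$ lying at $\omega$, and let $F_\omega=x^{-Eb_\omega}f_\omega\in A_\omega$ be the associated distinguished polynomial. By Weierstrass division,
\begin{equation}\label{lattice}
A/(f_B)\lra\prod_{\omega\in|B|}A_\omega/(F_\omega)
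\end{equation}
is a map between free $V$-modules of rank $\deg B$. For $0\le i<b_\omega$ the element $(y-\omega)^if_B/f_\omega$ maps to zero in all factors except the one at $\omega$. There it maps to $Y^i$ times a unit independent of $i$ times a power $x^j$ with $j\leq a$. Hence $x^a$ annihilates the cokernel of \eqref{lattice}, and the map is injective. The tuple $(G_2/G_1)_{\omega\in|B|}$ is therefore the image of some $u\in x^{q-a}A$, and $f_B$ divides $G_2-uG_1$. In the same way there is $u'\in x^{q-a}A$ such that $f_C$ divides $G_1-u'G_2$. Write
$$\tilde G_1=G_1-u'G_2=f_Cg_1',\qquad \tilde G_2=G_2-uG_1=f_Bg_2'.$$
These two elements generate $J^{[q]}$, so they form a regular sequence. It follows that $J'=(g_1',g_2')$.

At every $\omega$ we have $\tilde G\in x^{qm_\omega}\varepsilon\cdot(\sigma+x^{q-a}A_\omega^2)$. Let $\omega\notin|B|$. Since $v(B(\omega))\leq a$ and $q-2a\geq1$, we get in $A_\omega[1/x]$
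$$g_2'\in x^{qm_\omega}\varepsilon\cdot\Big(\frac{\sigma_2}{B(\omega)}(1+xA_\omega)+xA_\omega\Big).$$
If instead $\omega\in|B|$, then $\sigma_2=0$, and $f_B$ is a unit times $x^jF_\omega$ with $j\le a$. The prime element $x^{1/P}$ of $A_\omega$ does not divide $F_\omega$. Hence $g_2'\in x^{qm_\omega+q-2a}A_\omega\subseteq x^{qm_\omega+1}A_\omega$. The same two statements hold for $g_1'$, with $\sigma_1$ and $C$ in place of $\sigma_2$ and $B$. Taking the terms of lowest order in $x$ shows that $g'$ is admissible and gives (i) and (ii).

By additivity of intersection multiplicities,
$$q^2\col(J)=\col(\tilde G_1,\tilde G_2)=\col(J')+\col(f_B,\tilde G_1)+\col(f_C,\tilde G_2)-\col(f_B,f_C).$$
For $w\in A$, the number $\col(f_B,w)$ is the valuation of the determinant of multiplication by $w$ on $A/(f_B)$. This determinant can be computed on the right side of \eqref{lattice}. At $\omega\in|B|$, the element $\tilde G_1$ is a unit times $x^{qm_\omega}$, and $f_C$ is a unit times $C(\omega)$. Hence $\col(f_B,\tilde G_1)=q\sum b_\omega m_\omega$ and $\col(f_B,f_C)=\sum b_\omega v(C(\omega))$. Likewise $\col(f_C,\tilde G_2)=q\sum c_\omega m_\omega$. This proves (iii).
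\end{proof}

\begin{lemma}\label{start}
Let $\Omega\subset xK[x]$ be a finite set containing $0$, and let $s_\omega\in\PP^1(K)$ be given for $\omega\in\Omega$. There exist an integer $E$ as in Situation \ref{plane}, a power $Q$ of $p$, a pair $g\in K[[x,y]]^2$ and a polynomial $h_0\in K[x,y]$ such that the following hold for every $P$.
\begin{enumerate}
\item The pair $g$ is admissible with directions $s_\omega$.
\item The polynomial $h_0$ lies at $0$ and has degree $Q$ in $y$.
\item We have $((x^Q,y^Q):h_0)=(g_1,g_2)$ in $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma_\omega\in K^2$ represent $s_\omega$. By Lagrange interpolation there are $a\geq1$ and $g\in K[[x]][y]^2$ with $g(x,\omega)=x^a\sigma_\omega$ for all $\omega$. Adding suitable elements of $(x,y)^{a+1}$, we make $g_1,g_2$ a regular sequence in $K[[x,y]]$, and we keep $g(x,\omega)\equiv x^a\sigma_\omega$ modulo $x^{a+1}$. Then (i) holds for any $E$ larger than $a$ and all $v(\omega-\omega')$.

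Choose $c$ with $(x,y)^c\subseteq(g_1,g_2)$ and a power $Q>2c(E+1)$ of $p$. Express $x^Q,y^Q$ in terms of $g_1,g_2$ by a matrix with entries in $(x,y)^{Q-c}$. Its determinant $\Delta$ lies in $(x,y)^{2Q-2c}$. For two nested regular sequences one has $((x^Q,y^Q):(g_1,g_2))=(x^Q,y^Q,\Delta)$, see \cite[\S 2.3]{bh}. Gorenstein duality then gives $((x^Q,y^Q):\Delta)=(g_1,g_2)$, and this persists in the flat extension $A$.

Delete from $\Delta$ all monomials in $(x^Q,y^Q)$ and add $y^Q$. The resulting polynomial $h_0$ satisfies (iii). Its monomials $x^iy^j$ other than $y^Q$ have $i,j<Q$ and $i+j\geq2Q-2c$. Hence $i>Q-2c>2cE>E(Q-j)$, which is (ii).
\end{proof}

\section{Main results}

We now set up a periodic sequence of the operations of Lemma \ref{step}. The set $\Omega$ will consist of \emph{registers}, whose directions carry the data, and \emph{guards}. In each step $B$ is supported at one register, and $C$ is supported at half of the guards. The other guards copy the direction of that register, and they support $C$ in the next step. One special register, the point $0$, detects coincidences.

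\begin{situation}\label{program}
Let $K$ be algebraically closed, and let $\theta\in K$ be transcendental over $\FF_p$. We make the following choices in order.

\smallskip
\emph{(a) Rotations.} For $\nu\geq1$ put $a_\nu=\theta^\nu$ and $b_\nu=1-(1-\theta)^\nu$. The M\"obius transformations $M_1(s)=\theta s$ and $M_2(s)=1-(1-\theta)(1-s)$ satisfy $M_1(a_\nu)=a_{\nu+1}$ and $M_2(b_\nu)=b_{\nu+1}$.

Fix $\zeta\in\Fpbar\setminus\{0,1\}$, and call the maps $\Phi_{\beta,\gamma,\zeta}$ rotations. They form a conjugacy class of nontrivial elements of finite order in the simple group $\operatorname{PGL}_2(K)$. So every element of this group is a product of rotations. Choose rotations $\Phi_{\beta_j,\gamma_j,\zeta}$ and targets $i_j\in\{1,2\}$, for $j=1,\dots,d$, such that the rotations with target $i$, applied in the order of increasing $j$, compose to $M_i$. Choose distinct $\kappa_1,\kappa_2,\kappa_3\in\Fpbar$ different from all $\beta_j,\gamma_j$. They also differ from all $a_\nu,b_\nu$, which are transcendental.

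\smallskip
\emph{(b) Points.} Put $r=2d+5$ and $W=8r+9$. Choose distinct $\xi_0=0,\xi_1,\dots,\xi_r$ in $\Fpbar$ and a finite field $\FF_{q_0}$ containing them and $\zeta$. Let $\Omega$ consist of the registers $\rho_i=\xi_ix$ for $0\le i\le r$ and the guards
$$\eta_{i,u,\epsilon}=\xi_ix+ux^2+\epsilon x^W,\qquad 1\le i\le r,\quad u\in\{1,\zeta\},\quad\epsilon\in\{0,1\}.$$
We call $\epsilon$ the parity of the guard.

\smallskip
\emph{(c) Initial directions.} Give the registers $\rho_0,\rho_1,\dots,\rho_r$ the directions
$$\kappa_2,\ a_1,\ b_1,\ \kappa_1,\ \kappa_2,\ \kappa_3,\ \gamma_1,\ \beta_1,\ \dots,\ \gamma_d,\ \beta_d.$$
Give the guards of parity $1$ the direction $\kappa_2$, and those of parity $0$ the direction $\kappa_3$. Let $E,Q,g,h_0$ be as in Lemma \ref{start}.

\smallskip
\emph{(d) Divisors.} Choose a multiple $n>Q$ of $q_0-1$ and a power $q>2En(2r+2)$ of $q_0$. From now on $q$ is fixed. Put $\ell=4d+6$. Write each integer $\tau\geq1$ as $\tau=\ell(\nu-1)+\tau'$ with $1\le\tau'\le\ell$, and call $\nu$ the round of step $\tau$. Define an index $t(\tau)$ and a point $\alpha_\tau\in\PP^1(K)$ by the following table, where $j=1,\dots,d$.
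$$\begin{array}{c|ccc|cccc|ccc}
\tau'&1&2&3&4j&4j+1&4j+2&4j+3&\ell-2&\ell-1&\ell\\ \hline
t(\tau)&1&3&2&4&5&4+2j&5+2j&4&5&0\\
\alpha_\tau&a_\nu&\kappa_1&b_\nu&\kappa_2&\kappa_3&\gamma_j&\beta_j&\kappa_2&\kappa_3&\kappa_2
\end{array}$$
Also put $\alpha_{-1}=\kappa_3$ and $\alpha_0=\kappa_2$. With $\epsilon\equiv\tau\pmod 2$ put
$$B_\tau=n(2r+2)[\rho_{t(\tau)}],\qquad C_\tau=n\sum_{i,u}[\eta_{i,u,\epsilon}],$$
except that for $\tau'=4j+3$ with $1\le j\le d$ we add $[\eta_{i_j,\zeta,\epsilon}]-[\eta_{i_j,1,\epsilon}]$ to $C_\tau$. Since $\ell$ is even, $B_\tau$ and $C_\tau$ have period $\ell$.
\end{situation}

The table shows that
\begin{equation}\label{distinct}
\alpha_\tau\ne\alpha_{\tau-1}\ \text{ for all }\tau\geq0,\qquad \alpha_\tau\ne\alpha_{\tau-2}\ \text{ if }\tau'\ne3,\ell.
\end{equation}
Moreover
\begin{equation}\label{lech}
a_\nu=b_\nu\iff\nu\in\{1,p,p^2,\dots\}.
\end{equation}
Indeed, write $\nu=p^i\nu_0$ with $p\nmid\nu_0$. Then $a_\nu=b_\nu$ means $\theta^{\nu_0}+(1-\theta)^{\nu_0}=1$. This holds for $\nu_0=1$, and for $\nu_0>1$ the coefficient of $\theta$ on the left is $-\nu_0\ne0$.

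\begin{proposition}\label{run}
In Situation \ref{program}, let $P$ be any power of $p$, and let $f_\tau\in V[y]$ be of type $B_\tau+C_\tau$ for $\tau\ge1$. Define ideals of $A$ by
$$J_0=(g_1,g_2),\qquad J_\tau=(J_{\tau-1}^{[q]}:f_\tau).$$
Then Lemma \ref{step} applies at every step. The orders $m_\omega(\tau)$ of the resulting generators of $J_\tau$ satisfy
$$m_\omega(\tau)=qm_\omega(\tau-1)-\delta^\circ_\omega(\tau)+
\begin{cases}2n&\text{if $\omega=0$, $\tau'=3$ and $\nu\in\{1,p,p^2,\dots\}$,}\\0&\text{otherwise,}\end{cases}$$
where the integers $\delta^\circ_\omega(\tau)$ have period $\ell$ in $\tau$.
\end{proposition}

\begin{proof}
If the generators of $J_\tau$ have direction $s^{q^\tau}$ at $\omega$, we say that $\omega$ has \emph{position} $s$ after step $\tau$. All multipliers $\mu_\omega$ below lie in $\{0,1,\zeta,\infty\}$ and are fixed by the $q$-th power map. So Lemma \ref{step}(i) says that a step changes the position of $\omega$ by $\Phi_{\beta,\gamma,\mu_\omega}$, where now $\beta,\gamma$ are the positions on $|B_\tau|,|C_\tau|$. The positions on these two supports do not change.

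We prove by induction that before step $\tau$ the positions are as follows.
\begin{itemize}
\item[(1)] The guards with the parity of $\tau$ have position $\alpha_{\tau-1}$. The other guards have position $\alpha_{\tau-2}$.
\item[(2)] The registers $\rho_3,\dots,\rho_r$ have their initial positions. The positions of $\rho_1$ and $\rho_2$ arise from $a_\nu$ and $b_\nu$ by applying those rotations with target $1$, respectively $2$, for which $4j+3<\tau'$.
\item[(3)] The register $\rho_0$ has position $\kappa_2$ if $\tau'=1$, position $\kappa_1$ or $a_\nu$ if $\tau'=4$, and position $\alpha_{\tau-2}$ otherwise.
\end{itemize}
This holds for $\tau=1$. Assume it for $\tau$. Then $\rho_{t(\tau)}$ has position $\alpha_\tau$, and the points of $|C_\tau|$ have position $\alpha_{\tau-1}\ne\alpha_\tau$. So Lemma \ref{step} applies, with positions $\beta=\alpha_\tau$ and $\gamma=\alpha_{\tau-1}$. On $|B_\tau|\cup|C_\tau|$ the number $\delta_\omega$ depends only on $\omega$ and $\tau'$. There are three kinds of points outside these supports.

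\smallskip
\emph{A guard $\eta$ of the other parity.} It has contact $W$ with a guard in $|C_\tau|$, and contact at most $2$ with every register. Since $n\geq2$,
$$v(C_\tau(\eta))\geq(n-1)W>2n(2r+2)\geq v(B_\tau(\eta)).$$
Hence $\mu_\eta=0$. The position $\alpha_{\tau-2}$ of $\eta$ differs from $\gamma$, so it becomes $\beta=\alpha_\tau$. This gives (1) for $\tau+1$. Also $\delta_\eta=v(C_\tau(\eta))$, whether or not $\alpha_{\tau-2}=\beta$.

\smallskip
\emph{A register $\rho_i$ with $i\ne0,t(\tau)$.} The $n$-th power of every element of $\FF_{q_0}^\times$ is $1$, so $B_\tau(\rho_i)=x^{n(2r+2)}$. Let $c$ be the multiplicity of $\eta_{i,\zeta,\epsilon}$ in $C_\tau$. The lowest term of $C_\tau(\rho_i)$ is
$$(-x^2)^{2n-c}(-\zeta x^2)^c\prod_{i'\neq0,i}\big((\xi_i-\xi_{i'})x\big)^{2n}=\zeta^cx^{n(2r+2)}.$$
Thus $\delta_{\rho_i}=n(2r+2)$ whatever the position of $\rho_i$ is. The multiplier is $\zeta$ if $\tau'=4j+3$ and $i=i_j$, and it is $1$ otherwise. In the first case $(\beta,\gamma)=(\beta_j,\gamma_j)$, so the $j$-th rotation is applied to its target. As the rotations compose to $M_1$ and $M_2$, we get (2) for $\tau+1$, also at the end of a round.

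\smallskip
\emph{The register $\rho_0=0$, when $\tau'\ne\ell$.} Here $v(C_\tau(0))=2rn$ and $v(B_\tau(0))=2rn+2n$, so $\mu_0=\infty$. If the position of $\rho_0$ equals $\alpha_\tau$, then it stays fixed and $\delta_0=2rn$. Otherwise it becomes $\alpha_{\tau-1}$ and $\delta_0=2rn+2n$. By (3) and \eqref{distinct}, the first case occurs exactly when $\tau'=3$ and $a_\nu=b_\nu$. This gives (3) for $\tau+1$. For $\tau'=\ell$ the register $\rho_0$ supports $B_\tau$ and keeps its position $\kappa_2$, so (3) holds then as well.

\smallskip
This completes the induction. We have seen that all $\delta_\omega$ depend only on $\omega$ and $\tau'$, except that $\delta_0$ is smaller by $2n$ when $\tau'=3$ and $a_\nu=b_\nu$. Now use \eqref{lech}.
\end{proof}

\begin{proposition}\label{limit}
For the ideals of Proposition \ref{run}, the limit $\Lambda=\lim_{\tau\to\infty}\col(J_\tau)/q^{2\tau}$ exists, and there is $\Lambda^\circ\in\QQ$ with
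$$\Lambda=\Lambda^\circ-\frac{4n^2(r+1)q^{2\ell-3}}{q^\ell-1}\sum_{i=0}^\infty q^{-2\ell p^i}.$$
\end{proposition}

\begin{proof}
Let $e_\omega(\tau)$ be the multiplicity of $\omega$ in $B_\tau+C_\tau$, and let $c(\tau)$ be the last sum in Lemma \ref{step}(iii) for step $\tau$. Both are integers of period $\ell$. Dividing that formula by $q^{2\tau}$ and summing gives
$$\Lambda=\col(J_0)+\sum_{\tau=1}^\infty q^{-2\tau}\Big(c(\tau)-q\sum_\omega e_\omega(\tau)m_\omega(\tau-1)\Big).$$
The series converges absolutely, as $m_\omega(\tau)=O(q^\tau)$.

Let $m^\circ_\omega(\tau)$ solve the recursion of Proposition \ref{run} without its last term, with $m_\omega^\circ(0)=m_\omega(0)$. It is a rational multiple of $q^\tau$ plus a periodic sequence of rational numbers. Putting $m_\omega^\circ$ in place of $m_\omega$ in the formula for $\Lambda$ therefore gives a rational number $\Lambda^\circ$.

Each $\nu\in\{1,p,p^2,\dots\}$ adds $2nq^{\tau-\tau_\nu}$ to $m_0(\tau)$ for all $\tau\geq\tau_\nu=\ell(\nu-1)+3$. We have $e_0(\tau)=n(2r+2)$ if $\ell$ divides $\tau$, and $e_0(\tau)=0$ otherwise. So the contribution of $\nu$ to $\Lambda-\Lambda^\circ$ is
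$$-\sum_{j\geq\nu}q^{-2\ell j}\cdot q\cdot n(2r+2)\cdot2nq^{\ell j-1-\tau_\nu}
=-\frac{4n^2(r+1)q^{2\ell-3}}{q^\ell-1}\,q^{-2\ell\nu}.$$
Summing over $\nu$ proves the claim.
\end{proof}

It remains to combine the polynomials $f_\tau$ into one reduced equation. We use Mahler's theorem \cite{mahler} that $\sum_{i\ge0}\alpha^{k^i}$ is transcendental for every integer $k\ge2$ and every algebraic $\alpha$ with $0<|\alpha|<1$.

\begin{theorem}\label{main}
In Situation \ref{program} put $D=pQ(q^\ell-1)$. There is a polynomial $h\in K[x,y]$ such that $R=K[[x,y,z]]/(z^D-h)$ is a normal domain and
$$e_{HK}(R)=D\Big(1-\frac{\Lambda}{Q^2}\Big),$$
with $\Lambda$ as in Proposition \ref{limit}. This number is transcendental.
\end{theorem}

\begin{proof}
\emph{The equation.} For $1\le\tau\le\ell$ and $\omega\in|B_\tau+C_\tau|$ take the polynomial $(y-\omega)^{e_\omega(\tau)}$. There is one exception: for $\tau=\ell$ and $\omega=0$ take instead the two polynomials $h_0$ and $y^{n(2r+2)-Q}$. List all these polynomials as $\varphi_1=h_0,\varphi_2,\varphi_3,\dots$, and let $\tau(j)$ be the step to which $\varphi_j$ belongs. Put
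$$P=P_1=pq^\ell,\qquad P_j=pq^{\ell-\tau(j)}\quad(j\geq2).$$
Choose an integer $L>PEn(2r+2)$ prime to $p$. For constants $c_j\in K^\times$ put
$$\psi_j=\varphi_j+c_jx^{L/P_j}\in V[y],\qquad h=\prod_j\psi_j^{P_j}=\prod_j\big(\varphi_j^{P_j}+c_j^{P_j}x^L\big)\in K[x,y].$$
Each factor in the last product is monic in $y$, and its derivative with respect to $x$ is a nonzero constant times $x^{L-1}$. So it is squarefree. A given irreducible polynomial divides the $j$-th factor for at most one value of $c_j$. Choosing the $c_j$ one after the other, we can therefore make $h$ squarefree.

By the choice of $L$, the polynomial $\psi_j$ lies at the same point as $\varphi_j$. Hence $f_\tau=\prod_{\tau(j)=\tau}\psi_j$ has type $B_\tau+C_\tau$. We extend the $f_\tau$ with period $\ell$ and form the ideals $J_\tau$ of Proposition \ref{run}. Since $\psi_1\equiv h_0$ modulo $x^Q$, we have $J_0=((x^Q,y^Q):\psi_1)$. With
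$$N=q^\ell-1,\qquad H=\prod_{\tau=1}^\ell f_\tau^{\,q^{\ell-\tau}}$$
we have $h=(\psi_1^NH)^p$.

\smallskip
\emph{The multiplicity.} For $\nu\geq1$ put $k=(q^{\ell\nu}-1)/N$ and $q'=pQq^{\ell\nu}=Dk+pQ$. The ring $A$ is regular, so Frobenius powers commute with colons. Therefore $J_{\ell\nu}=(J_0^{[q^{\ell\nu}]}:H^k)$ and
$$J_{\ell\nu}^{[p]}=\big((x^{q'},y^{q'}):\psi_1^{\,pq^{\ell\nu}}H^{pk}\big)=\big((x^{q'},y^{q'}):\psi_1^{\,p}h^k\big).$$
It follows that
$$\col(x^{q'},y^{q'},\psi_1^{\,p}h^k)=q'^2-p^2\col(J_{\ell\nu}).$$
Put $w(j)=\col(x^{q'},y^{q'},h^j)$. As $\psi_1^{\,p}$ divides $h$, the left side lies between $w(k)$ and $w(k+1)$. Moreover $w(k+1)-w(k)\le w(1)=O(q')$ for $\nu\to\infty$.

The ring $R$ is free over $K[[x,y]]$ with basis $1,z,\dots,z^{D-1}$, and $z^{q'}=h^kz^{pQ}$ with $pQ<D$. Hence
\begin{align*}
\lambda(R/\fom^{[q']})&=(D-pQ)\,w(k)+pQ\,w(k+1)\\
&=D\big(q'^2-p^2\col(J_{\ell\nu})\big)+O(q').
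\end{align*}
Dividing by $q'^2$ gives the formula for $e_{HK}(R)$. It is transcendental by Proposition \ref{limit} and Mahler's theorem.

\smallskip
\emph{Normality.} The numbers $w(j)$, and hence $e_{HK}(R)$, do not change if we replace $h$ by $uh$ with $u=1+u_1x+u_2y$ and $u_1,u_2\in K$. We claim that for general $(u_1,u_2)$ the differential $d(uh)$ has only finitely many zeros in the open set $u\neq0$. On the curve $h=0$ this holds because $h$ is squarefree. Off this curve the condition $d(uh)=0$ reads
$$\frac{(u_1,u_2)}{1+u_1x+u_2y}=-\frac{(h_x,h_y)}{h}.$$
For a given point $(x,y)$ it has at most one solution $(u_1,u_2)$. So the solutions $(x,y,u_1,u_2)$ form a set of dimension at most two, whose general fiber over the $(u_1,u_2)$-plane is finite. This proves the claim. With $uh$ in place of $h$, the hypersurface $z^D=h$ has an isolated singularity at the origin. By Serre's criterion $R$ is a normal domain.
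\end{proof}

This proves Theorem \ref{intromain}, with $b=q^{2\ell}$. The next corollary and Theorem \ref{algebraic} together prove Theorem \ref{introfield}.

\begin{corollary}\label{anyfield}
Let $k$ be a field of characteristic $p$ which is not algebraic over $\FF_p$. Then there is a two-dimensional domain $k[[x,y,z]]/(H)$ with transcendental Hilbert-Kunz multiplicity.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to the algebraic closure of $k$. The coefficients of $h$ lie in a finite extension $k'$ of $k$. The ring $S=k'[[x,y,z]]/(z^D-h)$ is a domain with the same transcendental multiplicity. Let $R$ be the image of $k[[x,y,z]]$ in $S$. Then $S$ is finite over $R$, so $R$ is a two-dimensional domain, and hence a hypersurface. Its maximal ideal generates that of $S$, and \eqref{finite} applies.
\end{proof}

\section{Remarks and Examples}

We close with two consequences and some comments on the hypotheses.

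\begin{corollary}
Let $K\neq\Fpbar$ be algebraically closed of characteristic $p$. For every $d\geq2$ there is a $d$-dimensional normal hypersurface singularity over $K$ with transcendental Hilbert-Kunz multiplicity.
\end{corollary}

\begin{proof}
Adjoining power series variables to the ring of Theorem \ref{main} preserves both normality and the Hilbert-Kunz multiplicity.
\end{proof}

For $S=K[[x,y]]$, a nonzero $h\in(x,y)$ and $t>0$, the $F$-signature of the pair $(S,h^t)$ is
$$s(S,h^t)=\lim_{e\to\infty}p^{-2e}\lambda\big(S/((x^{p^e},y^{p^e}):h^{\lceil tp^e\rceil})\big),$$
see \cite{bst}.

\begin{corollary}
Let $K$ be algebraically closed of characteristic $p$. Then $s(K[[x,y]],h^t)$ is rational for all $h$ and all rational $t$ if $K=\Fpbar$. Otherwise it is transcendental for some $h$ and some rational $t$.
\end{corollary}

\begin{proof}
Let $t=a/D$ and $R=S[z]/(z^D-h)$. Counting with the basis $1,z,\dots,z^{D-1}$ as in the proof of Theorem \ref{main} gives
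$$e_{HK}\big((x,y,z^a)R\big)=D\big(1-s(S,h^t)\big).$$
Now apply Theorems \ref{algebraic} and \ref{main}.
\end{proof}

\begin{example}
In Theorem \ref{algebraic} it is not enough that the ring be defined over a finite field, if the ideal is not. In Situation \ref{program} take $P=1$ and $f_\tau=\prod_\omega(y-\omega)^{e_\omega(\tau)}$, and form $N$ and $H$ as in the proof of Theorem \ref{main}. Then $H\in\FF_q[x,y]$, and $\theta$ enters only through $g_1,g_2$. Consider $I=(g_1,g_2,z)$ in $R=K[[x,y,z]]/(z^N-H)$. For $q'=q^{\ell\nu}=Nk+1$ the same count gives
$$\lambda(R/I^{[q']})=N\col(g_1^{q'},g_2^{q'},H^k)+O(q')=N\big(q'^2\col(J_0)-\col(J_{\ell\nu})\big)+O(q').$$
So $e_{HK}(I)=N(\col(J_0)-\Lambda)$ is transcendental.
\end{example}

\begin{remark}
The exponent $D$ and the degree of $h$ in Theorem \ref{main} are very large, and we have not tried to reduce them. We do not know whether an irrational algebraic number can occur as a Hilbert-Kunz multiplicity in dimension two, as it does in dimension four \cite{truong}.
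\end{remark}

\begin{thebibliography}{99}

\bibitem{artin} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969), 23--58.

\bibitem{ar} M. Auslander and I. Reiten, \emph{Cohen-Macaulay modules for graded Cohen-Macaulay rings and their completions}, in: Commutative Algebra (Berkeley, 1987), Springer, 1989, 21--31.

\bibitem{bst} M. Blickle, K. Schwede and K. Tucker, \emph{$F$-signature of pairs: continuity, $p$-fractals and minimal log discrepancies}, J. London Math. Soc. 87 (2013), 802--818.

\bibitem{brenner} H. Brenner, \emph{The rationality of the Hilbert-Kunz multiplicity in graded dimension two}, Math. Ann. 334 (2006), 91--110; arXiv:math/0402180.

\bibitem{brennerfunction} H. Brenner, \emph{The Hilbert-Kunz function in graded dimension two}, Comm. Algebra 35 (2007), 3199--3213.

\bibitem{brennerirrational} H. Brenner, \emph{Irrational Hilbert-Kunz multiplicities}, arXiv:1305.5873.

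\bibitem{bh} W. Bruns and J. Herzog, \emph{Cohen-Macaulay Rings}, Cambridge University Press, 1993.

\bibitem{dlp} S. Das, S. Landsittel and V. A. Pham, \emph{Transcendental Hilbert-Kunz multiplicities}, arXiv:2607.28205.

\bibitem{kunz} E. Kunz, \emph{Characterizations of regular local rings of characteristic $p$}, Amer. J. Math. 91 (1969), 772--784.

\bibitem{langer} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004), 251--276.

\bibitem{langerchern} A. Langer, \emph{Intersection theory and Chern classes on normal varieties II}, arXiv:2611.21118.

\bibitem{lech} C. Lech, \emph{A note on recurring series}, Ark. Mat. 2 (1953), 417--421.

\bibitem{lw} G. Leuschke and R. Wiegand, \emph{Cohen-Macaulay Representations}, Math. Surveys Monogr. 181, Amer. Math. Soc., 2012.

\bibitem{lipman} J. Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. 107 (1978), 151--207.

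\bibitem{mahler} K. Mahler, \emph{Arithmetische Eigenschaften der L\"osungen einer Klasse von Funktionalgleichungen}, Math. Ann. 101 (1929), 342--366.

\bibitem{monsky} P. Monsky, \emph{The Hilbert-Kunz function}, Math. Ann. 263 (1983), 43--49.

\bibitem{monskyquartic} P. Monsky, \emph{On the Hilbert-Kunz function of $z^D-p_4(x,y)$}, J. Algebra 291 (2005), 350--372.

\bibitem{mt1} P. Monsky and P. Teixeira, \emph{$p$-Fractals and power series I. Some 2 variable results}, J. Algebra 280 (2004), 505--536.

\bibitem{mt2} P. Monsky and P. Teixeira, \emph{$p$-Fractals and power series II. Some applications to Hilbert-Kunz theory}, J. Algebra 304 (2006), 237--255.

\bibitem{takahashi} R. Takahashi, \emph{Classifying thick subcategories of the stable category of Cohen-Macaulay modules}, Adv. Math. 225 (2010), 2076--2116.

\bibitem{trivedi} V. Trivedi, \emph{Semistability and Hilbert-Kunz multiplicities for curves}, J. Algebra 284 (2005), 627--644.

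\bibitem{truong} H. L. Truong, \emph{Monsky's nodal cubic and the arithmetic of Frobenius invariants}, arXiv:2611.30790.

\bibitem{wahl} J. Wahl, \emph{Second Chern class and Riemann-Roch for vector bundles on resolutions of surface singularities}, Math. Ann. 295 (1993), 81--110.

\bibitem{wy} K.-i. Watanabe and K.-i. Yoshida, \emph{Hilbert-Kunz multiplicity and an inequality between multiplicity and colength}, J. Algebra 230 (2000), 295--317.

\bibitem{yoshino} Y. Yoshino, \emph{Cohen-Macaulay Modules over Cohen-Macaulay Rings}, London Math. Soc. Lecture Note Ser. 146, Cambridge University Press, 1990.

\end{thebibliography}

\end{document}
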